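\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wX}{\widetilde X}

\begin{document}
\title{Holonomy Asymptotics along Rays in Hitchin Components}
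\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed Riemann surface and $G$ a split real simple Lie group of any rank. We compute the exponential growth rates of all singular values and eigenvalues of the holonomy along every ray in the Hitchin base spanned by one holomorphic differential, of any degree and with zeros of any order. The rates are sums of Weyl-ordered periods over the saddle connections of a flat geodesic. The formula holds on the larger class of isotrivial rays, and for parallel transport between pairs of points this is the largest rotation-invariant class on which such a formula can hold. For almost every ray we prove, by a different method, that the growth rates of the eigenvalues exist, depend only on the spectral curve, and are rational combinations of its periods.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

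Let $S$ be a closed oriented surface of genus $g\ge2$ with fundamental group $\Gamma$, and let $G$ be the split real form of a complex simple Lie group $G_\C$ of adjoint type. Once a complex structure $X$ on $S$ is chosen, the non-abelian Hodge correspondence \cite{Hit87,Don,Cor,Sim} equips each polystable Higgs bundle $(E,\Phi)$ with a harmonic metric $h$, for which $\nabla_h+\Phi+\Phi^{*_h}$ is flat. Hitchin \cite{Hit92} deduced that one component of the character variety of $G$ is parametrized by
\[
\B=\bigoplus_{i=1}^r H^0(X,K^{d_i}),\qquad \dim_\R\B=N:=(2g-2)\dim G,
\]
where $d_1,\dots,d_r$ are the degrees of basic invariant polynomials $p_1,\dots,p_r$. We write $\rho_b$ for the Hitchin representation corresponding to $b\in\B$. Multiplying the Higgs field by $t$ replaces $b$ by $t\cdot b=(t^{d_i}b_i)_i$. The growth of the holonomy as $t\to+\infty$ is the subject of the Hitchin WKB problem of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}.

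Collier and Li \cite{CL}, Mochizuki \cite{Moc}, and Sagman and Smillie \cite{SS} determined this growth along suitable paths that avoid the points where eigenvalues of $\Phi$ collide. A closed curve need not have such a representative, and formulas valid for all closed curves have been obtained only in low rank. For $\mathrm{PSL}(2,\R)$ they go back to Wolf \cite{Wolf}. Cubic differentials in $\mathrm{PSL}(3,\R)$ were treated by Loftin, Tamburelli and Wolf \cite{LTW} and by Reid \cite{Reid}. Ma \cite{Ma} recently settled quartic differentials in $\mathrm{PSp}(4,\R)$ by computing Stokes matrices, and proposed cyclic rays in $\mathrm{SL}(n,\R)$ and sextic rays in $G_2$ as the next cases. We treat all split groups and differentials of all degrees.

Let $\mathfrak a$ be a Cartan subspace, $\mathfrak t=\mathfrak a\otimes\C$, $\Delta$ the set of roots and $W$ the Weyl group. For $H\in\mathfrak a$, let $H^+$ be the $W$-translate of $H$ in the closed positive chamber $\overline{\mathfrak a^+}$. A point $b\in\B$ determines a $\mathfrak t$-valued one-form $\phi$, defined up to $W$, by $p_i(\phi)=b_i$. For a path $c$, put
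\[
\LL_b(c)=\int_c\bigl(-2\re\phi(\dot c)\bigr)^+\in\overline{\mathfrak a^+}.
\]
For $x,y$ in the universal cover $\wX$, let $\mu_b(x,y)$ be the Cartan projection of the parallel transport of $\rho_b$ from $x$ to $y$, measured in the harmonic metric. Let $\lambda_b(\gamma)$ be the Jordan projection of the holonomy along $\gamma\in\Gamma$.

We call $b\neq0$ \emph{isotrivial} if $\phi=v\,q^{1/m}$ for some $v\in\mathfrak t$ and $q\in H^0(X,K^m)$. Every point with a single nonzero coordinate $b_i=q$ is isotrivial: take $m=d_i$ and choose $v$ with $p_k(v)=\delta_{ik}$. For isotrivial $b$, let $[x,y]$ denote the geodesic from $x$ to $y$ in the singular flat metric $|q|^{2/m}$, and let $c_\gamma$ be a closed geodesic representing $\gamma$. If $c_\gamma=c_1*\dots*c_l$ is its decomposition into straight segments, then
\[
\LL_b(c_\gamma)=\sum_{i=1}^l\Bigl(-2\re\int_{c_i}\phi\Bigr)^+ .
\]
Our first result is the following.

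\begin{theorem}\label{thm:A}
Let $b\in\B$ be isotrivial, let $b_j\to b$ in $\B$, and let $t_j\to+\infty$. Then, for all $x,y\in\wX$ and all nontrivial $\gamma\in\Gamma$,
\[
\lim_{j\to\infty}\frac{\mu_{t_j\cdot b_j}(x,y)}{t_j}=\LL_b([x,y]),
\qquad
\lim_{j\to\infty}\frac{\lambda_{t_j\cdot b_j}(\gamma)}{t_j}=\LL_b(c_\gamma).
\]
\end{theorem}

The points $b_j$ need not be isotrivial, and $v$ need not be regular. The theorem covers the cyclic Higgs bundles in the Hitchin section of every split group, including sextic differentials for $G_2$. For $\mathrm{SL}(n,\R)$ it reads as follows.

\begin{corollary}\label{cor:SL}
Let $2\le m\le n$ and $0\ne q\in H^0(X,K^m)$. Let $\Hol_t$ be the holonomy of the Higgs bundle in the $\mathrm{SL}(n,\R)$-Hitchin section with characteristic polynomial $y^n-tq\,y^{n-m}$. Let $\phi_1,\dots,\phi_n$ consist of the $m$-th roots of $q$ and $n-m$ zeros. Let $v_{i,1}\ge\dots\ge v_{i,n}$ be the numbers $-2\re\int_{c_i}\phi_k$ in decreasing order. Then the singular values $\sigma_k$, measured in the harmonic metric at a point of $c_\gamma$, and the eigenvalues $\lambda_k$ satisfy
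\[
\lim_{t\to+\infty}\frac{\log\sigma_k(\Hol_t(c_\gamma))}{t^{1/m}}
=\lim_{t\to+\infty}\frac{\log|\lambda_k(\Hol_t(c_\gamma))|}{t^{1/m}}
=\sum_{i=1}^l v_{i,k},\qquad 1\le k\le n .
\]
\end{corollary}

The case $m=n=3$ is the holonomy formula of \cite{LTW}, and $m=n=4$ is the main theorem of \cite{Ma}.

One might hope that for every $b$ the limit is obtained by integrating along a well-chosen path. This is false, and the isotrivial points form the largest subset of $\B\setminus\{0\}$, invariant under $b\mapsto e^{i\theta}\cdot b$, on which it holds for all pairs $x,y$. Write $|H|_1=\sum_{\alpha\in\Delta}|\alpha(H)|$.

\begin{theorem}\label{thm:B}
Suppose that $b\ne0$ is not isotrivial. For every $\theta$ outside one class modulo $\pi$, the point $b'=e^{i\theta}\cdot b$ has the following property. There are $x,y\in\wX$ such that
\[
\lim_{t\to+\infty}\frac{|\mu_{t\cdot b'}(x,y)|_1}{t}<\inf_c|\LL_{b'}(c)|_1,
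\]
where $c$ ranges over all paths from $x$ to $y$.
\end{theorem}

The limit on closed curves nevertheless exists for almost every ray. Let $X^\circ\subset X$ be the set where the covectors $\alpha(\phi)$, $\alpha\in\Delta$, are pairwise distinct. These covectors form a finite covering $\Sigma_b\subset T^*X$ of $X^\circ$, with tautological one-form $\eta$. Let $\Pi_b\subset\R$ be the $\Q$-span of the periods of $\re\eta$ along closed loops in $\Sigma_b$. We call $b$ \emph{non-resonant} if $\dim_\Q\Pi_b\ge N$. Let $\M$ be the irreducible component of the moduli space of $G_\C$-Higgs bundles that contains the Hitchin section.

\begin{theorem}\label{thm:C}
Lebesgue almost every $b\in\B$ is non-resonant. If $b$ is non-resonant, there is a nonzero function $L_b:\Gamma\to\overline{\mathfrak a^+}$ such that
\[
\lim_{j\to\infty}\frac{\lambda_{t_j\cdot b_j}(\gamma)}{t_j}=L_b(\gamma),
\qquad \alpha(L_b(\gamma))\in\Pi_b ,
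\]
for all $b_j\to b$, $t_j\to+\infty$, $\gamma\in\Gamma$ and $\alpha\in\Delta$. The limit is unchanged if the Hitchin section is replaced by any Higgs bundles in $\M$ lying over the points $t_j\cdot b_j$.
\end{theorem}

It is predicted in \cite{KNPS} that a generic spectral curve determines the growth rates. Theorem~\ref{thm:C} confirms this for closed curves and almost every spectral curve, although we do not construct the universal building proposed there. Since the limits in Theorems~\ref{thm:A} and~\ref{thm:C} are nonzero, we obtain a statement about Parreau's compactification by projectivized Jordan projections \cite{Par}.

\begin{corollary}\label{cor:WL}
If $b$ is isotrivial or non-resonant, then $\rho_{t\cdot b'}$ converges to a point of the Weyl-chamber length boundary as $t\to+\infty$ and $b'\to b$. In particular, almost every ray converges.
\end{corollary}

\subsection*{Outline of the proof and future directions}
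The proofs in \cite{LTW,Ma} analyze a planar model at each zero of $q$. We use no such model. Local estimates give the upper bound in Theorem~\ref{thm:A} for all curves, and the lower bound for closed geodesics that miss the zeros. Positivity of the cross-ratio of a Hitchin representation \cite{BGLPW} shows that the spectral radius is supermultiplicative on elements with disjoint, coherently oriented axes. We then build an arbitrary geodesic by splicing lines that pass the zeros alternately on the left and on the right. Supermultiplicativity carries the lower bound across each splice.

For Theorem~\ref{thm:C} we regard a degenerating sequence as a representation over a valued field, as in \cite{MS,KNPS}. The value group of its trace field has rational rank at most $N$, and we prove that it contains $\Pi_b$. For non-resonant $b$ the two groups are therefore equal. Every subsequential limit then lies in the countable set $\Pi_b$, while the set of such limits is an interval.

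Two questions remain open. We do not know whether the limit exists along rays that are neither isotrivial nor non-resonant. Also, Theorem~\ref{thm:C} does not say which periods occur.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes conventions and derives the inequality for spectral radii. Section~\ref{sec:local} contains the analysis, and Section~\ref{sec:flat} the splicing argument. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:hol}, and Theorem~\ref{thm:C} in Section~\ref{sec:generic}.

\section{Preliminaries and notations}\label{sec:prelim}

In this section we reduce the problem to vector bundles and state the results on flat surfaces and positivity that we need.

\subsection{Parallel transport and linear representations}
For a harmonic bundle $(E,\Phi,h)$ on $X$, let $T(x,y)$ be the parallel transport of $\nabla_h+\Phi+\Phi^*$ from $x$ to $y$ in $\wX$. Norms are taken with respect to $h$, and $\Lambda$ denotes the spectral radius. The holonomy $\Hol(\gamma)$ is $T(x,\gamma x)$, viewed as an automorphism of the fiber at $x$. It is conjugate to $\rho(\gamma)^{-1}$, where $\rho$ is the action of $\Gamma$ on flat sections over $\wX$.

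For each fundamental weight, fix a positive multiple $\omega$ that is the highest weight of an irreducible representation $V_\omega$ of $G$. These $\omega$ form a basis of $\mathfrak a^*$. The harmonic bundle associated with $\rho_b$ and $V_\omega$ has Higgs eigenvalues $\nu(\phi)$, where $\nu$ runs over the weights of $V_\omega$. Moreover,
\begin{equation}\label{eq:weights}
\log\|T(x,y)\|=\omega(\mu_b(x,y)),\quad
\log\Lambda(\Hol(\gamma))=\omega(\lambda_b(\gamma)),\quad
\max_\nu\nu(H)=\omega(H^+)
\end{equation}
for $H\in\mathfrak a$.

\subsection{Isotrivial points and the induced flat metrics}
A nonzero point $b$ is isotrivial if and only if $[\phi]\in\mathbb P(\mathfrak t)$ is locally constant. Indeed, suppose that $\phi=v\psi$ for a multivalued scalar form $\psi$, so that $b_i=p_i(v)\psi^{d_i}$. Let $m=\gcd\{d_i:p_i(v)\ne0\}$. Then $q=\psi^m$ is a product of integer powers of the nonzero $b_i/p_i(v)$, so it is a meromorphic differential on $X$. It is holomorphic because a positive power of it is.

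The metric $|q|^{2/m}$ is flat, with cone angle $2\pi(1+k/m)$ at a zero of order $k$. Thus $\wX$ is a CAT(0) plane whose boundary is the circle $\partial\Gamma$; see \cite{BH}. A path is a geodesic if and only if it is straight away from the zeros and makes an angle of at least $\pi$ on each side at every zero. Each nontrivial $\gamma\in\Gamma$ has an axis, which runs from the repelling point $\gamma^-\in\partial\Gamma$ to the attracting point $\gamma^+$. We call a geodesic \emph{regular} if it contains no zero of $q$.

\begin{theorem}[\cite{BGKT}, {\cite[Theorem~1.7(a)]{Vor}}]\label{thm:dense}
The unit tangent vectors of regular closed geodesics are dense in the unit tangent bundle of the complement of the zeros.
\end{theorem}

The result is stated in \cite{Vor} for translation surfaces. We apply it to a component of the branched cover on which $q^{1/m}$ is single valued.

\subsection{Positivity}
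Let $\rho$ be a Hitchin representation, acting on $V=V_\omega$. By \cite{Lab,FG}, see also \cite{GLW}, there are equivariant maps $\xi:\partial\Gamma\to\mathbb P(V)$ and $\xi^*:\partial\Gamma\to\mathbb P(V^*)$ with the following properties.
\begin{itemize}
\item If $a\ne a'$, then $\xi^*(a)$ does not vanish on $\xi(a')$.
\item If $\gamma\ne1$, then $\rho(\gamma)$ has a unique eigenvalue of maximal modulus, and it is simple. The corresponding eigenlines of $\rho(\gamma)$ and of its transpose are $\xi(\gamma^+)$ and $\xi^*(\gamma^-)$.
\end{itemize}
These maps come from a positive curve of flags, so \cite[Theorem~A]{BGLPW} applies. For distinct cyclically ordered points $a_1,a_2,a_3,a_4$, and nonzero $s_i\in\xi(a_i)$ and $\sigma_i\in\xi^*(a_i)$, it gives
\begin{equation}\label{eq:cr}
\left|\frac{\sigma_3(s_1)\,\sigma_4(s_2)}{\sigma_3(s_2)\,\sigma_4(s_1)}\right|>1 .
\end{equation}

\begin{definition}
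Two nontrivial elements $\gamma,\delta\in\Gamma$ are \emph{aligned} if $\gamma^-,\delta^-,\delta^+,\gamma^+$ are distinct and occur in this order for one of the two orientations of $\partial\Gamma$. A linear representation $\rho$ of $\Gamma$ is \emph{supermultiplicative} if
\[
\Lambda(\rho(\gamma\delta))\ge\Lambda(\rho(\gamma))\,\Lambda(\rho(\delta))
\]
for every aligned pair.
\end{definition}

Alignment is preserved by exchanging $\gamma$ and $\delta$, and by inverting both. So the same inequality then holds with $\Hol$ in place of $\rho$. The next lemma is an oriented form of the surgery inequalities for positively ratioed representations; compare \cite{MZ}.

\begin{lemma}\label{lem:super}
A Hitchin representation acting on $V_\omega$ is supermultiplicative.
\end{lemma}

\begin{proof}
Let $\gamma,\delta$ be aligned. Let $I$ be the closed arc from $\delta^+$ to $\gamma^+$ that contains neither repelling point. The element $\gamma\delta$ maps $I$ into its interior, so $a=(\gamma\delta)^+$ lies in the interior of $I$. The point $\delta a$ lies strictly between $\delta^+$ and $a$. Hence $\delta a,a,\gamma^-,\delta^-$ are cyclically ordered.

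Choose nonzero $s\in\xi(a)$, $\sigma_\gamma\in\xi^*(\gamma^-)$ and $\sigma_\delta\in\xi^*(\delta^-)$, and put $s'=\rho(\delta)s\in\xi(\delta a)$. Abbreviating $\Lambda(\rho(\cdot))$ to $\Lambda(\cdot)$, we have
\[
|\sigma_\delta(s')|=\Lambda(\delta)|\sigma_\delta(s)|,\qquad
\Lambda(\gamma\delta)|\sigma_\gamma(s)|=|\sigma_\gamma(\rho(\gamma)s')|=\Lambda(\gamma)|\sigma_\gamma(s')| .
\]
Therefore
\[
\frac{\Lambda(\gamma\delta)}{\Lambda(\gamma)\Lambda(\delta)}
=\left|\frac{\sigma_\gamma(s')\,\sigma_\delta(s)}{\sigma_\gamma(s)\,\sigma_\delta(s')}\right|,
\]
which exceeds $1$ by \eqref{eq:cr}.
\end{proof}

\section{Local estimates}\label{sec:local}

The estimates of this section are much weaker than those of \cite{CL,Moc,SS}. We include proofs because we need them for sequences whose normalized spectral curves vary and may become non-reduced.

A \emph{convergent sequence} consists of numbers $t_j\to+\infty$ and harmonic bundles $(E_j,\Phi_j,h_j)$ of rank $n$ on $X$, with $\operatorname{tr}\Phi_j=0$, such that the characteristic polynomials of $\Phi_j/t_j$ converge. Let $\phi_1,\dots,\phi_n$ be the roots of the limit polynomial. For a real tangent vector $\zeta$, set
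\[
A_j(\zeta)=-\frac{\Phi_j(\zeta)+\Phi_j(\zeta)^*}{t_j},\qquad
F(\zeta)=\max_i\bigl(-2\re\phi_i(\zeta)\bigr)\ge0 .
\]
The operator $A_j(\zeta)$ is Hermitian. A flat section $s$ satisfies $\nabla_\zeta s=t_jA_j(\zeta)s$, where $\nabla$ is the Chern connection. Exterior powers of a convergent sequence are again convergent.

\subsection{The Higgs field}
\begin{lemma}\label{lem:normal}
Write $\Phi_j=\varphi_j\,dz$ on a coordinate disk. Uniformly on compact subsets,
\[
|\varphi_j|=O(t_j),\qquad |\nabla\varphi_j|+|[\varphi_j,\varphi_j^*]|=o(t_j^2).
\]
The eigenvalues of $A_j(\zeta)$ converge to the numbers $-2\re\phi_i(\zeta)$, uniformly for bounded $\zeta\in TX$.
\end{lemma}

\begin{proof}
Simpson's estimate, in the form \cite[Proposition~2.1]{Moc}, says that if the eigenvalues of $\varphi$ are bounded by $M$ on a disk, then $|\varphi|\le C_1M+C_2$ on a smaller disk. The constants depend only on the rank and the radii. This gives the first bound.

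Suppose that the second bound fails along a subsequence at points $z_j$. Use the coordinate $w=t_j(z-z_j)$. The metrics $h_j$ become harmonic maps to $\mathrm{GL}(n,\C)/\mathrm U(n)$, with uniformly bounded differentials, on disks exhausting $\C$. Compose them with isometries so that they agree at $0$. By elliptic regularity a subsequence converges smoothly on compact sets. The limit is a harmonic bundle on $\C$ with bounded Higgs field $\varphi\,dw$, and $|\nabla\varphi|+|[\varphi,\varphi^*]|>0$ at $0$. Hitchin's equation gives
\[
\partial_w\partial_{\bar w}|\varphi|^2=|\nabla_w\varphi|^2+|[\varphi,\varphi^*]|^2 .
\]
A bounded subharmonic function on $\C$ is constant, so the right side vanishes. This is a contradiction.

It follows that, in unitary frames, every limit of matrices $\varphi_j(z_j)/t_j$ is normal. The eigenvalues of the Hermitian part of a normal matrix are the real parts of its eigenvalues. The last assertion follows by compactness.
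\end{proof}

Write $F(c)=\int_cF(\dot c)$. A flat section satisfies $d\log|s|=t_j\langle A_js,s\rangle/|s|^2$. Hence, for every piecewise $C^1$ path $c$ from $x$ to $y$,
\begin{equation}\label{eq:upper}
\limsup_{j\to\infty}t_j^{-1}\log\|T_j(x,y)\|\le F(c).
\end{equation}

\subsection{Growth of flat sections}
\begin{lemma}\label{lem:growth}
Let $c$ be a smooth path, possibly defined on $[0,\infty)$, with bounded velocity and acceleration. Assume that $F=F(\dot c)$ is $C^1$ with bounded derivative. Assume also that, for some $\kappa>0$, none of the numbers $-2\re\phi_i(\dot c)$ ever lies in $(F-\kappa,F)$. For a nonzero flat section $s$ along $c$, let $e$ be the derivative of $t_j^{-1}\log|s|$.

For each $0<\delta<\kappa/2$ there is $j_0$ with the following property. If $j\ge j_0$ and $e\ge F-\delta$ at time $0$, then $e\ge F-\delta$ at all later times. The number $j_0$ depends on $c$ only through $\kappa$ and the above bounds.
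\end{lemma}

\begin{proof}
Put $u=s/|s|$ and $A=A_j(\dot c)$. Then $e=\langle Au,u\rangle$ and $\nabla u=t_j(A-e)u$. By Lemma~\ref{lem:normal} we have $|\nabla A|=o(t_j)$, so
\[
\dot e=2t_j|(A-e)u|^2+\langle(\nabla A)u,u\rangle=2t_j|(A-e)u|^2+o(t_j).
\]
Suppose that $e=F-\delta$ at some time. For large $j$, the distance from $e$ to the spectrum of $A$ is then at least $\delta/2$. Thus $\dot e-\dot F\ge t_j\delta^2/2-o(t_j)>0$ at that time, and $e$ cannot drop below $F-\delta$.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose that the multiplicities of the eigenvalues $\phi_i$ are constant near $x_0$, and let $f_i(x)=-2\re\int_{x_0}^x\phi_i$. There are a neighborhood $U$ of $x_0$ and, for large $j$, bases $s_{j,1},\dots,s_{j,n}$ of flat sections over $U$ such that
\[
\Bigl|\sum_i z_is_{j,i}\Bigr|_x=e^{o(t_j)}\max_i|z_i|\,e^{t_jf_i(x)},
\]
uniformly in $x\in U$ and $z\in\C^n$.
\end{lemma}

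\begin{proof}
Let $\psi_1,\dots,\psi_k$ be the distinct eigenvalues. Choose a coordinate disk centered at $x_0$ so that
\[
-\re\psi_1(\zeta)>\dots>-\re\psi_k(\zeta),
\]
with uniform gaps, throughout the disk and for all nearly horizontal unit vectors $\zeta$ pointing to the right. Fix points $p$ and $p'$ of the disk on the negative and positive real axes. Choose $U$ so small that, for $x\in U$, the coordinate segments from $p$ to $x$ and from $x$ to $p'$ have such directions.

Let $\zeta_0$ be the horizontal unit vector field. Let $P_i\subset E_j$ be the sum of the eigenspaces of $A_j(\zeta_0)$ with eigenvalues close to $-2\re\psi_i(\zeta_0)$. The $P_i$ are mutually orthogonal. Since the limits of $\varphi_j/t_j$ are normal, $A_j(\zeta)$ differs by $o(|\zeta|)$ from the operator that acts on each $P_i$ by $-2\re\psi_i(\zeta)$.

Let $V_{\le i}$ be the flat subbundle that equals $P_1\oplus\dots\oplus P_i$ at $p$, and let $d$ be its rank. Apply Lemma~\ref{lem:growth} to the flat line $\bigwedge^dV_{\le i}\subset\bigwedge^dE_j$, along the segment from $p$ to $x$. On this exterior power the largest limit eigenvalue is simple, with a uniform gap. We have $e=F+o(1)$ at $p$, and hence also at $x$. It follows that $V_{\le i}$ is $o(1)$-close to $P_1\oplus\dots\oplus P_i$, uniformly on $U$.

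Starting from $p'$ gives, in the same way, a flat subbundle $V_{\ge i}$ that is $o(1)$-close to $P_i\oplus\dots\oplus P_k$ on $U$. Then $V_i=V_{\le i}\cap V_{\ge i}$ is flat and $o(1)$-close to $P_i$. So the $V_i$ are asymptotically orthogonal, and every nonzero flat section of $V_i$ satisfies $d\log|s|=t_j(-2\re\psi_i+o(1))$. Take in each $V_i$ a flat basis that is orthonormal at $x_0$.
\end{proof}

\section{Length functions on flat surfaces}\label{sec:flat}

This section involves only the flat geometry of a nonzero $q\in H^0(X,K^m)$. Let $F:TX\to[0,\infty)$ be a continuous function that is given in each flat chart by a translation-invariant sublinear function. Finsler metrics of this kind appear in \cite{Reid,PS}. For $x,y\in\wX$, let $d(x,y)$ be the infimum of $F(c)$ over all paths from $x$ to $y$. The function $d$ is $\Gamma$-invariant, satisfies the triangle inequality, and is bounded by a multiple of the flat distance. It need not be symmetric.

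\begin{proposition}\label{prop:rigid}
Let $\tau:\Gamma\to\R$ satisfy
\begin{enumerate}
\item[(i)] $\tau(\gamma\delta)\ge\tau(\gamma)+\tau(\delta)$ whenever $\gamma$ and $\delta$ are aligned;
\item[(ii)] $\tau(\gamma)\ge F([x,\gamma x])$ whenever $x$ lies on a regular axis of $\gamma$.
\end{enumerate}
Then for all $x,y\in\wX$ and $\varepsilon>0$ there is $\gamma\in\Gamma$ with
\begin{equation}\label{eq:cal}
\tau(\gamma)\ge F([x,y])+d(y,\gamma x)-\varepsilon .
\end{equation}
\end{proposition}

\subsection{Calibrated lines}
By a \emph{line} we mean an oriented bi-infinite geodesic $\ell$ in $\wX$. Its endpoints are denoted by $\ell^-,\ell^+\in\partial\Gamma$.

\begin{definition}
A line $\ell$ is \emph{calibrated} if, for every positively oriented segment $[x,y]\subset\ell$, every $\varepsilon>0$ and all neighborhoods $U^\pm$ of $\ell^\pm$, some $\gamma\in\Gamma$ satisfies \eqref{eq:cal} and
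\begin{equation}\label{eq:dyn}
\gamma(\partial\Gamma\setminus U^-)\subset U^+ .
\end{equation}
\end{definition}

By the triangle inequality, \eqref{eq:cal} for a segment implies \eqref{eq:cal} for its subsegments, with the same $\gamma$. If $U^\pm$ are disjoint closed arcs, then \eqref{eq:dyn} implies that $\gamma\neq1$ and $\gamma^\pm\in U^\pm$.

Call a line \emph{left-straight} if its angle on the left equals $\pi$ at every zero that it meets. Define \emph{right-straight} lines in the same way. A segment with no zero in its interior extends to a line of either type.

\begin{lemma}\label{lem:straight}
Left-straight and right-straight lines are calibrated.
\end{lemma}

\begin{proof}
First let $\ell$ be a regular axis of an element $\gamma$. For large $k$, the element $\gamma^k$ satisfies \eqref{eq:dyn}, and $y$ lies between $x$ and $\gamma^kx$. By (ii),
\[
\tau(\gamma^k)\ge F([x,y])+F([y,\gamma^kx])\ge F([x,y])+d(y,\gamma^kx).
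\]
So $\ell$ is calibrated.

Now let $\ell$ be left-straight. Each compact segment of $\ell$ bounds, on its left, a thin Euclidean rectangle with no zero in its interior. By Theorem~\ref{thm:dense}, regular axes run through this rectangle arbitrarily close to $\ell$ and arbitrarily nearly parallel to it. Thus there are regular axes $\ell_k$ converging to $\ell$ locally uniformly, such that the $F$-lengths of corresponding segments $[x_k,y_k]\to[x,y]$ converge. The endpoints $\ell_k^\pm$ converge to $\ell^\pm$. Also, $d(y_k,\gamma x_k)-d(y,\gamma x)\to0$ uniformly in $\gamma$. So the defining property passes from the $\ell_k$ to $\ell$. The right-straight case is symmetric.
\end{proof}

\subsection{Splicing at a zero}
\begin{lemma}\label{lem:splice}
Let $\ell_1,\ell_2$ be calibrated lines through a point $p$. Suppose that $\ell_1^-,\ell_2^-,\ell_2^+,\ell_1^+$ are distinct and occur in this order for one of the orientations of $\partial\Gamma$. Let $\ell$ follow $\ell_1$ up to $p$ and $\ell_2$ afterwards. If $\ell$ is a geodesic, then it is calibrated.
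\end{lemma}

\begin{proof}
It suffices to consider segments $[x,y]\subset\ell$ containing $p$. Choose pairwise disjoint closed arcs $U_i^\pm$ around the points $\ell_i^\pm$, as small as we wish. There are $\gamma_1,\gamma_2$ with $\gamma_i(\partial\Gamma\setminus U_i^-)\subset U_i^+$ and
\[
\tau(\gamma_1)\ge F([x,p])+d(p,\gamma_1x)-\varepsilon,\qquad
\tau(\gamma_2)\ge F([p,y])+d(y,\gamma_2p)-\varepsilon .
\]
Since $\gamma_i^\pm\in U_i^\pm$, the two elements are aligned. Moreover,
\[
d(y,\gamma_2\gamma_1x)\le d(y,\gamma_2p)+d(p,\gamma_1x).
\]
Hence (i) gives
\[
\tau(\gamma_2\gamma_1)\ge F([x,y])+d(y,\gamma_2\gamma_1x)-2\varepsilon .
\]
Finally, $U_1^+$ is disjoint from $U_2^-$, so $\gamma_2\gamma_1$ maps the complement of $U_1^-$ into $U_2^+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Write $[x,y]=c_1*\dots*c_l$, where no $c_i$ has a zero in its interior. We construct calibrated lines $\ell_i\supset c_1*\dots*c_i$. From the terminal point of $c_i$ onwards, including that point, $\ell_i$ will be left-straight for odd $i$ and right-straight for even $i$. The proposition follows from the existence of $\ell_l$.

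Let $\ell_1$ be the left-straight line containing $c_1$. Suppose that $\ell_i$ has been constructed with $i$ odd; the even case is the mirror image. Let $p$ be the terminal point of $c_i$, and let $\ell'$ be the right-straight line containing $c_{i+1}$. It is calibrated by Lemma~\ref{lem:straight}. Let $\ell_{i+1}$ follow $\ell_i$ up to $p$ and $\ell'$ afterwards. This is a geodesic because $c_i*c_{i+1}$ is one. If $\ell_{i+1}$ equals $\ell_i$ or $\ell'$, it is calibrated.

Otherwise, the forward ray of $\ell_i$ from $p$ leaves $\ell_{i+1}$ at some zero. There the left angle of $\ell_i$ is $\pi$, while that of $\ell_{i+1}$ is larger. So the ray leaves to the left. By uniqueness of geodesics it never meets $\ell_{i+1}$ again. Distinct rays from $p$ have distinct endpoints, so $\ell_i^+$ lies in the open arc of $\partial\Gamma$ to the left of $\ell_{i+1}$. In the same way, the backward ray of $\ell'$ leaves $\ell_{i+1}$ to the right, and $\ell'^-$ lies in the open arc to the right.

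The endpoints of $\ell_{i+1}$ are $\ell_i^-$ and $\ell'^+$. Hence $\ell_i^-,\ell'^-,\ell'^+,\ell_i^+$ are distinct and cyclically ordered. By Lemma~\ref{lem:splice}, $\ell_{i+1}$ is calibrated.
\end{proof}

\section{Asymptotic holonomy}\label{sec:hol}

We first prove a statement about vector bundles, and then apply it to the representations $V_\omega$.

\subsection{Supermultiplicative sequences}
\begin{theorem}\label{thm:linear}
Consider a convergent sequence whose limit eigenvalues are $\phi_i=z_iq^{1/m}$, with $z_i\in\C$ and $0\neq q\in H^0(X,K^m)$. Suppose that the monodromy representations are supermultiplicative. Then, for all $x,y\in\wX$ and all nontrivial $\gamma\in\Gamma$,
\[
\lim_{j\to\infty}\frac{\log\|T_j(x,y)\|}{t_j}=F([x,y]),\qquad
\lim_{j\to\infty}\frac{\log\Lambda(\Hol_j(\gamma))}{t_j}=F(c_\gamma).
\]
\end{theorem}

\begin{proof}
The function $F$ is of the type considered in Section~\ref{sec:flat}. Put
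\[
\tau(\gamma)=\liminf_{j\to\infty}t_j^{-1}\log\Lambda(\Hol_j(\gamma)).
\]
Hypothesis (i) of Proposition~\ref{prop:rigid} holds by supermultiplicativity.

To check (ii), let $c$ be a regular closed geodesic representing $\gamma$, with unit speed and length $|c|$. The numbers $-2\re\phi_i(\dot c)$ are constant along $c$, so Lemma~\ref{lem:growth} applies to $c$ traversed infinitely often. Start with a top eigenvector of $A_j(\dot c)$. For small $\delta>0$ and large $j$, we obtain
\[
\log\|\Hol_j(\gamma)^k\|\ge k\,t_j\bigl(F(c)-\delta|c|\bigr)\qquad\text{for all }k\ge1 .
\]
Letting $k\to\infty$, then $j\to\infty$, and then $\delta\to0$ gives $\tau(\gamma)\ge F(c)$.

Now fix $x,y$ and $\varepsilon>0$, and choose $\gamma$ satisfying \eqref{eq:cal}. We have
\[
\Lambda(\Hol_j(\gamma))\le\|T_j(y,\gamma x)\|\,\|T_j(x,y)\|.
\]
Applying \eqref{eq:upper} to the first factor gives
\[
F([x,y])+d(y,\gamma x)-\varepsilon\le\tau(\gamma)\le d(y,\gamma x)+\liminf_{j\to\infty}t_j^{-1}\log\|T_j(x,y)\| .
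\]
Cancel $d(y,\gamma x)$ and let $\varepsilon\to0$. Together with \eqref{eq:upper} for the path $[x,y]$, this proves the first formula.

For the second, take $x$ on an axis of $\gamma$, and let $M_j=\Hol_j(\gamma)$ act on the fiber at $x$. The first formula gives $t_j^{-1}\log\|M_j^k\|\to kF(c_\gamma)$ for each $k\ge1$. The Cayley--Hamilton theorem gives $\|M_j^n\|\le2^n\Lambda(M_j)\|M_j\|^{n-1}$, and also $\Lambda(M_j)\le\|M_j\|$. These two inequalities yield the limit.
\end{proof}

\subsection{Main results for isotrivial rays}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
For each $\omega$, the harmonic bundles associated with $\rho_{t_j\cdot b_j}$ and $V_\omega$ form a convergent sequence, with limit eigenvalues $\nu(v)q^{1/m}$. Their monodromies are supermultiplicative by Lemma~\ref{lem:super}. By \eqref{eq:weights}, $F(c)=\omega(\LL_b(c))$ for every path $c$. So Theorem~\ref{thm:linear} gives both formulas after applying $\omega$. The $\omega$ form a basis of $\mathfrak a^*$.
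\end{proof}

Corollary~\ref{cor:SL} is the case $G=\mathrm{PSL}(n,\R)$, with scaling parameter $t^{1/m}$. By Theorem~\ref{thm:dense}, some regular closed geodesic satisfies $\re\phi(\dot c)\neq0$, so $\gamma\mapsto\LL_b(c_\gamma)$ is not identically zero. This proves Corollary~\ref{cor:WL} for isotrivial $b$.

\begin{remark}
Inequality \eqref{eq:cr} is proved in \cite{BGLPW} for all $\Theta$-positive representations and the fundamental weights attached to $\Theta$. Theorem~\ref{thm:linear} therefore applies to these as well, for instance to maximal representations. Some hypothesis of this kind is needed. For an abelian differential $\psi\ne0$, the Higgs field $t\operatorname{diag}(\psi,-\psi)$ on the trivial bundle has trivial holonomy along every commutator.
\end{remark}

\subsection{Failure of the path formula}
The obstruction is a fold in the local map $x\mapsto-2\re\int^x\phi$. Such folds are the caustics studied in \cite{KNPS}.

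\begin{proof}[Proof of Theorem~\ref{thm:B}]
A branch of $\phi$ is single valued on some compact connected branched cover of $X$. Since $b$ is not isotrivial, there are roots $\alpha,\beta$ for which $R=\beta(\phi)/\alpha(\phi)$ is a nonconstant meromorphic function on this cover. It takes every real value. So we may choose a point $x_0$, away from the ramification, at which $R$ is real, $dR\ne0$, $\alpha(\phi)\ne0$, and the eigenvalues of $\operatorname{ad}\phi$ have locally constant multiplicities. We identify a neighborhood of $x_0$ with an open subset of $\wX$.

Put $f=-2\re\int_{x_0}e^{i\theta}\phi$ and $f_\nu=\nu(f)$ for $\nu\in\Delta$. Use the coordinate
\[
w=w_1+iw_2=-2e^{i\theta}\int_{x_0}\alpha(\phi).
\]
Then $f_\alpha=w_1$ and $\partial f_\beta/\partial w_2=-\im R$. For all $\theta$ outside one class modulo $\pi$, the line $w_1=0$ is transverse at $x_0$ to the smooth curve $\im R=0$. For such $\theta$, the restriction of $f_\beta$ to this line has a nondegenerate critical point at $x_0$.

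Consequently, on a small closed disk $U$ centered at $x_0$, the map $f_{\alpha\beta}=(f_\alpha,f_\beta)$ vanishes only at $x_0$. There are also points $x,y$ on the line $w_1=0$, on opposite sides of $x_0$ and arbitrarily close to it, with $f_{\alpha\beta}(x)=f_{\alpha\beta}(y)$.

Shrinking $U$, apply Lemma~\ref{lem:split} to the adjoint bundle. The quantity $|\mu|_1$ is the sum of the absolute values of the logarithms of the singular values in the adjoint representation. Therefore
\[
\lim_{t\to+\infty}t^{-1}|\mu_{t\cdot b'}(x,y)|_1=\sum_{\nu\in\Delta}|f_\nu(y)-f_\nu(x)|=:D .
\]
On the other hand, $|\cdot|_1$ is $W$-invariant and linear on $\overline{\mathfrak a^+}$. So $|\LL_{b'}(c)|_1=\sum_\nu\int_c|df_\nu|$ for paths $c$ in $U$.

A path from $x$ that leaves $U$ satisfies $|\LL_{b'}(c)|_1\ge\min_{\partial U}|f_{\alpha\beta}|-|f_{\alpha\beta}(x)|$. This is larger than $D$ once $x$ and $y$ are close to $x_0$. Fix such $x$ and $y$. A path from $x$ to $y$ inside $U$ crosses the diameter $w_2=0$, on which $f_{\alpha\beta}$ omits the value $f_{\alpha\beta}(x)$. So $\int_c|df_\alpha|+|df_\beta|$ is bounded below by a positive constant, although $\alpha$ and $\beta$ contribute nothing to $D$. Each other root contributes at least as much to $|\LL_{b'}(c)|_1$ as to $D$. Hence $\inf_c|\LL_{b'}(c)|_1>D$.
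\end{proof}

\section{Non-resonant rays}\label{sec:generic}

In this section we prove Theorem~\ref{thm:C}. Positivity plays no role here.

\subsection{Periods}
The following proposition rests on the familiar fact that periods give local coordinates on the Hitchin base; see \cite{DM}.

\begin{proposition}\label{prop:ae}
Almost every $b\in\B$ is non-resonant.
\end{proposition}

\begin{proof}
The bundles $K^{d_i}$ are base point free. By Bertini's theorem, for $b$ in a nonempty Zariski open set, $X^\circ$ is nonempty and the discriminant $\prod_{\alpha\in\Delta}\alpha(\phi)$ has simple zeros. Fix such a $b$. The cameral cover $Y\to X$, on which $\phi$ is single valued, is then smooth. At each ramification point it has the form $z=w^2$, and $\prod_{\alpha>0}\alpha(\phi/dz)$ vanishes to first order in $w$.

Let $\dot b\ne0$ be a tangent vector at $b$. The corresponding variation of $\phi$ is $\dot\phi=(d_\phi p)^{-1}\dot b\neq0$, where $p=(p_1,\dots,p_r)$. The Jacobian of $p$ is a constant multiple of $\prod_{\alpha>0}\alpha$. So $\dot\phi/dz$ has at most a simple pole in $w$, and $\dot\phi$ is holomorphic on $Y$ because $dz=2w\,dw$. Some $\alpha(\dot\phi)$ is a nonzero holomorphic form on $Y$, and so it has a period with nonzero real part.

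Choose loops in $Y$ lying over $X^\circ$ that generate $H_1(Y)$. They persist for nearby $b$, and the periods of the forms $\re\alpha(\phi)$ along them lie in $\Pi_b$. We have shown that these periods define an immersion near $b$. Hence $N$ of them form a real coordinate system. Outside countably many hyperplanes, these coordinates are linearly independent over $\Q$.
\end{proof}

\subsection{Split local systems}
Fix $b$ with $X^\circ\ne\emptyset$, so that $X\setminus X^\circ$ is finite. A \emph{branch} is a local one-form $-2\re\alpha(\phi)$ on $X^\circ$, with $\alpha\in\Delta$. Branches correspond to local sheets of $\Sigma_b$.

By a \emph{valued field} we mean a field containing $\C$, with a real non-archimedean absolute value that is trivial on $\C$. We use two standard facts; see \cite{Ber,BGR}. Any two valued extensions of a valued field embed isometrically over it into a common one. Every valued field has a spherically complete extension, over which every finite-dimensional ultrametric normed space has an orthogonal basis.

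The next definition is an elementary substitute for an equivariant harmonic map to a building \cite{GS}.

\begin{definition}
Let $\V$ be a local system on $X$ of finite-dimensional vector spaces over a valued field $\F$. A \emph{splitting} of $\V$ is a family of norms on the stalks $\V_x$, $x\in X^\circ$, with the following property. Near each point of $X^\circ$ there are a basis of sections $e_i$ and functions $f_i$ such that
\[
\Bigl\|\sum_iz_ie_i\Bigr\|_x=\max_i|z_i|\,e^{f_i(x)} .
\]
Each $df_i$ is required to be zero or a branch, and each branch may occur at most once. We call such a basis \emph{adapted}, and we call $\V$ with a splitting a \emph{split system}.
\end{definition}

Let $(e_i)$ and $(e_i')$ be adapted bases on a connected open set, with $e_i=\sum_kT_{ki}e'_k$. Then
\begin{equation}\label{eq:trans}
|T_{ki}|\,e^{f'_k}\le e^{f_i},
\end{equation}
and similarly for $T^{-1}$. It follows that a splitting extends to any larger valued field, by the same formula. It also induces norms on exterior powers, for which the vectors $e_I$ are orthogonal and have norm $e^{f_I}$, where $f_I=\sum_{i\in I}f_i$.

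The functions $f_i$ are harmonic. By the maximum principle, \eqref{eq:trans} is strict everywhere if $df'_k\ne df_i$. Since $\sum_k(T^{-1})_{ik}T_{ki}=1$, for each $i$ there is $k$ for which \eqref{eq:trans} is an equality. Hence the branches occurring in $\V$ do not depend on the adapted basis. They form a union $\Sigma_\V$ of components of $\Sigma_b$.

If $df_i$ is a branch, this $k$ is unique, and we call $T_{ki}$ the \emph{leading coefficient}. Let $\mathfrak m=\{z\in\F:|z|<1\}$. The strict inequalities show that leading coefficients multiply, modulo $1+\mathfrak m$, when changes of basis are composed. So they form a \v Cech cocycle on $\Sigma_\V$. Its holonomy along a loop $\ell\subset\Sigma_\V$ is an element $Y(\ell)\in\F^\times/(1+\mathfrak m)$. Since $\log|T_{ki}|=f_i-f_k'$,
\begin{equation}\label{eq:Y}
\log|Y(\ell)|=\pm2\re\int_\ell\eta .
\end{equation}

\begin{lemma}\label{lem:sub}
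If $\V$ is split and $\W\subset\V$ is a local subsystem, then $\W$ and $\V/\W$ are split, and $\Sigma_\V=\Sigma_\W\cup\Sigma_{\V/\W}$.
\end{lemma}

\begin{proof}
Let $w=\sum_Iw_Ie_I$ be a local generator of the top exterior power of $\W$. The function
\[
\psi=\log\|w\|=\max_I(\log|w_I|+f_I)
\]
is well defined up to an additive constant. It is subharmonic with bounded gradient, so it extends subharmonically across $X\setminus X^\circ$. Its Laplacian is a nonnegative measure on $X$. The total mass is zero by Stokes' theorem, because $d\psi$ is globally defined. Thus $\psi$ is harmonic.

If $I$ attains the maximum at one point, then by the maximum principle it does so on a neighborhood. The space $\W$ has a basis $e_i+\sum_{k\notin I}z_{ik}e_k$, $i\in I$, where $z_{ik}=\pm w_{(I\setminus i)\cup k}/w_I$. On this neighborhood $|z_{ik}|e^{f_k}\le e^{f_i}$. Hence these vectors, together with the $e_k$ for $k\notin I$, again form an adapted basis of $\V$. It induces adapted bases of $\W$ and $\V/\W$.
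\end{proof}

\begin{lemma}\label{lem:common}
Let $\|\cdot\|$ and $\|\cdot\|'$ be two splittings of the same local system. Near each point of $X^\circ$ there is a basis adapted to both, with $df_i=df_i'$ for every $i$. In particular, $\Sigma_\V$ and $Y$ do not depend on the splitting.
\end{lemma}

\begin{proof}
Let $\nu_k(x)$ be the logarithm of the norm of the identity of $\bigwedge^k\V_x$, from the first norm to the second. Locally it is a maximum of functions $\mathrm{const}+f'_J-f_I$. So it is subharmonic with bounded gradient on $X^\circ$, and it extends subharmonically to $X$. Hence it is constant.

Take bases $(e_i)$ and $(e'_i)$ adapted to the two splittings, and write $e_i=\sum_kT_{ki}e'_k$. Then
\[
\nu_1=\max_{k,i}\bigl(\log|T_{ki}|+f'_k-f_i\bigr).
\]
A term attaining the maximum at one point equals $\nu_1$ nearby, by the maximum principle. Renumber so that it is the term $k=i=1$. Then $df_1=df_1'$.

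Replace $e_1'$ by $e_1$, and replace $e_i$ by $e_i-(T_{1i}/T_{11})e_1$ for $i>1$. The maximality of the chosen term shows that both new bases are adapted. The transition matrix is now block diagonal, with blocks $1$ and $T'$, and $\|T'\|\le e^{\nu_1}$. It follows that $\log\|\bigwedge^kT'\|=\nu_{k+1}-\nu_1$ is constant for every $k$. We can therefore repeat the argument with $T'$, and conclude by induction.
\end{proof}

\begin{proposition}\label{prop:value}
Let $\V$ be a split system with $\Sigma_\V=\Sigma_b$, over an algebraically closed valued field $\F$. Let $\K\subset\F$ be an algebraically closed subfield containing $\C$ and all eigenvalues of the monodromy. Then $\Pi_b\subset\log|\K^\times|$. Moreover, some eigenvalue of the monodromy has absolute value different from $1$.
\end{proposition}

\begin{proof}
Let $\ell$ be a loop in $\Sigma_b$. By Lemma~\ref{lem:sub}, there is an irreducible split subquotient $\W$ of $\V$ with $\ell\subset\Sigma_\W$. The traces of $\W$ lie in the algebraically closed field $\K$. By Burnside's theorem, $\W$ is obtained from a local system over $\K$ by extension of scalars.

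Let $y\in\F^\times$ represent the holonomy $Y(\ell)$ of $\W$. Suppose that $|y|\notin|\K^\times|$. Since $|\K^\times|$ is divisible, the nonzero terms of any sum $\sum a_ky^k$ with $a_k\in\K$ have distinct absolute values. Thus $y$ is transcendental over $\K$, and $y\mapsto2y$ defines an isometric automorphism of $\K(y)$. So there are a valued field $\F'$ and isometric embeddings $\iota_1,\iota_2:\F\to\F'$ that agree on $\K$ and satisfy $\iota_2(y)=2\iota_1(y)$.

Extending scalars along $\iota_1$ and $\iota_2$ gives two splittings of one and the same local system over $\F'$. Their holonomies along $\ell$ are $\iota_1(y)$ and $2\iota_1(y)$. By Lemma~\ref{lem:common}, these agree modulo $1+\mathfrak m$. This is impossible, since $|2-1|=1$. Hence $|y|\in|\K^\times|$. The first assertion follows from \eqref{eq:Y} and divisibility.

Suppose that all eigenvalues have absolute value $1$, and let $\rho$ be the monodromy of $\W$. Choose $\gamma_i\in\Gamma$ such that the $\rho(\gamma_i)$ form a basis of the endomorphism algebra. In the dual basis for the trace form, $\rho(\gamma)$ has coordinates $\operatorname{tr}\rho(\gamma\gamma_i)$, which have absolute value at most $1$. So $\rho(\Gamma)$ is bounded. Over a spherically complete extension of $\F$, it therefore preserves a norm with an orthogonal basis. This norm is a splitting in which no branch occurs. Since $\Sigma_\W\ne\emptyset$, this contradicts Lemma~\ref{lem:common}.
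\end{proof}

\subsection{Main result for non-resonant rays}
We use the following standard facts \cite{Fal,Sim2}. The character variety of $G_\C$ has dimension $N$, the non-abelian Hodge correspondence is a homeomorphism, and the Hitchin map $\M\to\B$ is proper. The fibers of this map are connected. Indeed, the finite map in its Stein factorization has irreducible source and admits a section, so it is an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first assertion is Proposition~\ref{prop:ae}. Let $b$ be non-resonant, and take Higgs bundles in $\M$ over $t_j\cdot b_j$, where $b_j\to b$ and $t_j\to+\infty$. Write $\lambda_j(\gamma)$ for the Jordan projections of their holonomies. Their adjoint bundles form a convergent sequence, with limit eigenvalues $\alpha(\phi)$ and $0$.

\smallskip\noindent\emph{Step 1: a split system.}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. On complex sequences $z=(z_j)$ with $\sup_j|z_j|^{1/t_j}<\infty$, put $|z|=\lim_{\mathcal U}|z_j|^{1/t_j}$. The quotient by the sequences with $|z|=0$ is a valued field $\F$. It is algebraically closed, because the roots of a monic polynomial are bounded in terms of its coefficients.

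Apply the same construction to sequences of local flat sections of the adjoint bundles, with $\|s\|_x=\lim_{\mathcal U}|s_j|_x^{1/t_j}$. By Lemma~\ref{lem:normal}, the conditions of boundedness and of vanishing do not depend on $x$. We obtain a local system $\V$ over $\F$. By Lemma~\ref{lem:split}, the norms $\|\cdot\|_x$ are a splitting with $\Sigma_\V=\Sigma_b$. The eigenvalues of the monodromy of $\V$ are the classes of the sequences of eigenvalues of the adjoint monodromies.

\smallskip\noindent\emph{Step 2: limits are periods.}
Let $\K\subset\F$ be the algebraic closure of the field generated over $\C$ by the traces of the monodromy of $\V$. It contains all eigenvalues. The adjoint traces are regular functions on a variety of dimension $N$, so any $N+1$ of them satisfy a polynomial relation. Hence $\operatorname{trdeg}_\C\K\le N$.

Elements of $\K^\times$ whose logarithmic absolute values are linearly independent over $\Q$ are algebraically independent over $\C$, since distinct monomials in them have distinct absolute values. This is Abhyankar's inequality, and it gives $\dim_\Q\log|\K^\times|\le N$. By Proposition~\ref{prop:value} and non-resonance,
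\[
\log|\K^\times|=\Pi_b .
\]
The adjoint holonomy along $\gamma$ has an eigenvalue of modulus $e^{\alpha(\lambda_j(\gamma))}$ for each root $\alpha$. Therefore $\lim_{\mathcal U}\alpha(\lambda_j(\gamma))/t_j\in\Pi_b$. As $\mathcal U$ was arbitrary, every subsequential limit of $\alpha(\lambda_j(\gamma))/t_j$ lies in $\Pi_b$.

\smallskip\noindent\emph{Step 3: convergence.}
Fix $\gamma$, $\alpha$ and a norm on $\B$. Let $Z_k$ be the set of pairs $(t,z)$ such that $t\ge k$ and $z\in\M$ lies over $t\cdot b'$ for some $b'$ with $|b'-b|\le1/k$. The Hitchin map is proper and surjective with connected fibers, so $Z_k$ is connected.

Let $\lambda_z(\gamma)$ be the Jordan projection of the holonomy of $z$ along $\gamma$. The function $u(t,z)=\alpha(\lambda_z(\gamma))/t$ is continuous on $Z_k$, and it is bounded by Simpson's estimate. So $\bigcap_k\overline{u(Z_k)}$ is a nested intersection of compact intervals, and hence a nonempty interval. This interval is exactly the set of subsequential limits considered in Step~2, taken over all sequences. It is thus contained in the countable set $\Pi_b$, and so it is a single point.

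This proves that $\lambda_j(\gamma)/t_j$ converges to a limit $L_b(\gamma)$ that does not depend on the sequence, and that $\alpha(L_b(\gamma))\in\Pi_b$. The last assertion of Proposition~\ref{prop:value} shows that $L_b$ is not identically zero.
\end{proof}

This also completes the proof of Corollary~\ref{cor:WL}.

\end{document}
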